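\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EB}{\widetilde{\mathbb{E}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}

\title{Exponential Tails and the Balkovsky--Fouxon Law for\\
Passive Scalars in Stochastic Navier--Stokes Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article proves that a weakly diffusive passive scalar, stirred by the two-dimensional
stochastic Navier--Stokes equations, has a probability density function (PDF) with exponential
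tails, as predicted for smooth chaotic flows in the 1990s. The scalar is sustained either by a
Gaussian source or by a mean gradient. With a source and diffusivity $\kappa$, the probability
of exceeding a level $a$ has a logarithm of order $-a^2/(L+a)$, where $L=\log\kappa^{-1/2}$,
for levels up to a negative power of $\kappa$. The exact rate is also identified. It is the
function predicted by Balkovsky and Fouxon, which is determined by the moment Lyapunov exponents
of the flow. This function gives a lower bound for every source. The bound is attained by every
source for $a$ up to a multiple of $L$, and throughout the tail in the limit of a source with
short correlation length. The proofs use the Gaussianity of the scalar conditioned on the
velocity, which reduces the problem to large deviations of a random controllability Gramian.
\end{abstract}

\noindent\textbf{Key words.} passive scalar intermittency, exponential tails, conditional
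Gaussian structure, controllability Gramian, moment Lyapunov exponent

\smallskip
\noindent\textbf{AMS subject classifications.} 76F25, 60F10, 60H15, 37H15

\section{Introduction}
A passive scalar, such as a dye or a weak temperature field, is carried by a fluid without
acting on it. Although its equation is linear, its large fluctuations are often much more
frequent than a Gaussian law allows. Exponential tails in the one-point probability density
function (PDF) were proposed by Pumir, Shraiman and Siggia \cite{PSS} and measured in
\cite{Gollub,JW}. The theory is most complete in the Batchelor regime \cite{Bat}, where the
velocity is smooth and the diffusivity $\kappa$ is small. There, exponential tails were derived
in \cite{SS} for an imposed mean gradient, and in \cite{CFKL}, together with a Gaussian core,
for a random source. Balkovsky and Fouxon \cite{BF} expressed the whole PDF through the large
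deviations of Lagrangian stretching, for arbitrary time correlations of the flow. These
derivations replace the velocity by a random linear field and postulate its statistics. Whether
the predictions hold for a flow that solves the equations of fluid mechanics has remained open.

Rigorous results on scalar tails concern special velocity fields. For random shear flows, which
have no chaotic trajectories, heavy tails were established in \cite{Majda,BM,BoM,MT}. For linear
flows that are white in time, the exponential rate was computed in \cite{BGK} by harmonic
analysis. On the other hand, for the stochastic Navier--Stokes equations, Bedrossian, Blumenthal
and Punshon-Smith proved Lagrangian chaos \cite{BBPS1}, exponential mixing
\cite{BBPS2,BBPS3} and a cumulative form of Batchelor's spectrum \cite{BBPS4}. The last result
shows that the scalar variance is of order $|\log\kappa|$. Later work on forced scalars
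\cite{CR,LM,BC} also studies second order statistics. The mixing estimates readily give an
exponential upper bound on the tails with an unspecified constant. They give no lower bound, so
they do not distinguish exponential tails from Gaussian ones.

Our starting point is the analysis of conditional Gaussian systems by Chen, Majda and Tong
\cite{CMT}, which was developed to solve Fokker--Planck equations in large dimensions. They
write a non-Gaussian PDF as an average of Gaussian densities indexed by the trajectory of part
of the system. They then bound the conditional covariance by a controllability Gramian over a
time window, and control the trajectory with a Lyapunov function. A forced scalar has the same
structure, with the velocity as the conditioning variable. Indeed, conditioning on the velocity
is also the first step in \cite{CFKL,BF}. In \cite{CMT} a window of fixed length suffices. The
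tails are produced by long windows, so here the exact large deviations of the Gramian are
needed.

Our first result, Theorem~\ref{thm:tails}, gives the Gaussian core and the exponential tails for
every viscosity and every smooth homogeneous source. Theorem~\ref{thm:BF} proves the
Balkovsky--Fouxon law with its exact constants. Both follow from
Propositions~\ref{prop:lower} and~\ref{prop:upper} on the conditional variance. The lower bound
comes from steering a single tangent vector, which keeps a whole cloud of diffusing particles
together. The upper bound comes from a Lyapunov function for pairs of particles with the strong
singularity $|y-y'|^{-(2-p)}$, $0<p<1$. Finally, Theorem~\ref{thm:grad} proves exponential tails
in the presence of a mean gradient.

Section~\ref{sec:review} describes the model and the known results that we use. The theorems are
stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs} and the appendix.
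Section~\ref{sec:disc} discusses what is left open.

\section{Review of passive scalars in stochastic Navier--Stokes flows}\label{sec:review}
\subsection{The model and its conditional Gaussian structure}
On $\T^2=(\mathbb R/2\pi\mathbb Z)^2$ consider
\begin{subequations}
\begin{align}
\partial_tu+u\cdot\nabla u+\nabla P&=\nu\Delta u+Q\dot W,\qquad \nabla\cdot u=0,\label{eq:NS}\\
\partial_t\theta+u\cdot\nabla\theta&=\kappa\Delta\theta+\sum_jb_j\dot\beta_j.\label{eq:scalar}
\end{align}
\end{subequations}
The assumptions on \eqref{eq:NS} are those of \cite{BBPS2,BBPS3}. The viscosity $\nu>0$ is
arbitrary and $W$ is a cylindrical Wiener process. The operator $Q$ is diagonal in the real
Fourier basis, with eigenvalues comparable to $|k|^{-\alpha}$ for some $\alpha>5$. The phase
space $\bfH\subset C^3$ consists of the mean zero, divergence free fields in $H^\sigma$, where
$\max\{4,\alpha-2\}<\sigma<\alpha-1$. There is a unique invariant measure $\mu$, and
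$(u_t)_{t\in\mathbb R}$ denotes the stationary solution.

The $\beta_j$ are independent Brownian motions, independent of $u$, and the $b_j$ are smooth
with mean zero. We assume
\[
\sum_jb_j(x)b_j(y)=\chi(x-y),\qquad \chi\in C^\infty(\T^2),\quad\chi(0)=1.
\]
Thus $|\chi|\le1$ and $\int\chi=0$. The correlation length of the source is measured by
\[
\ell(\chi)=\inf\{\ell>0:\ |\chi(x)|\le\ell\text{ whenever }|x|\ge\ell\}.
\]

Let $\calE_{s,t}$ be the solution operator of \eqref{eq:scalar} without the source. The
stationary scalar is $\theta_t=\sum_j\int_{-\infty}^t\calE_{s,t}b_j\,d\beta_j(s)$. We study
$\Theta=\theta_0(x)$, where $x$ is an independent uniform point of $\T^2$. If the forcing in
\eqref{eq:NS} is homogeneous, any fixed $x$ gives the same law. Conditioned on $u$ and $x$, the
variable $\Theta$ is a centered Gaussian with variance
\begin{equation}\label{eq:R}
R=\int_0^\infty\rho(t)\,dt,\qquad\rho(t)=\sum_j|\calE_{-t,0}b_j(x)|^2 .
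\end{equation}
This is a diagonal entry of the controllability Gramian of \cite{CMT}. The PDF of $\Theta$ is
the mixture
\[
f_\kappa(a)=\E\big[(2\pi R)^{-1/2}e^{-a^2/(2R)}\big],
\]
which is even and nonincreasing in $|a|$. Let $X,X'$ be solutions of
\begin{equation}\label{eq:back}
dX_t=-u_{-t}(X_t)\,dt+\sqrt{2\kappa}\,dB_t,\qquad X_0=x,
\end{equation}
with independent Brownian motions, and let $\EB$ average over such molecular noises only. Then
\begin{equation}\label{eq:rho}
0\le\rho(t)=\EB\,\chi(X_t-X_t')\le1 .
\end{equation}
We also use Nash's bound: since $\nabla\cdot u=0$, the kernel of $\calE_{s,s+t}$ is doubly
stochastic and at most $C(1+(\kappa t)^{-1})$, with $C$ independent of $u$.

Throughout,
\[
L=\log\kappa^{-1/2}.
\]
Positive constants $c,C$ may change from line to line. They never depend on $\kappa$, on the
level $a$, or on the length $T$ of a time window.

\subsection{Lagrangian chaos and mixing}
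Let $\Phi_{s,t}$ be the flow of $u$. For a point $x_0$ and a unit vector $v_0$, put
\[
x_t=\Phi_{0,t}(x_0),\quad A_{s,t}=D\Phi_{s,t}(x_s),\quad
S_t=\log|A_{0,t}v_0|,\quad v_t=e^{-S_t}A_{0,t}v_0 .
\]
The process $Z_t=(u_t,x_t,\pm v_t)$ is Markov, and $S_t$ is an additive functional of it. We have
$|S_t|\le\Lambda_t:=\int_0^t(\|u_s\|_\infty+\|\nabla u_s\|_\infty)\,ds$. A subscript on $\PP$ or
$\E$ indicates the initial state. Without one, $u$ is stationary and $x_0,v_0$ are independent
and uniform.

Let $\varphi_{s,t}$ be the flow of $dY=u_t(Y)dt+\sqrt{2\kappa}\,dB$, with the same $B$ for all
initial points. It preserves area, and $\calE_{s,t}g=\EB\,g\circ\varphi_{s,t}^{-1}$. With
$Y_t=\varphi_{0,t}(y)$ and $Y_t'=\varphi_{0,t}(y')$, $y\ne y'$, the two-point process
$\Xi_t=(u_t,Y_t,Y_t')$ is Markov. The distance $r_t=|Y_t-Y_t'|$ satisfies
$r_t\ge e^{-\Lambda_t}r_0$.

The following four results are taken from the literature.

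\medskip\noindent\textbf{(K1)} \cite[Section 3]{BBPS2}. Let
$V_{\beta,\eta}(u)=(1+\|u\|_{\bfH}^2)^\beta\exp(\eta\|\operatorname{curl}u\|_{L^2}^2)$. For
small $c,\eta>0$, all $b,\beta\ge0$ and $r<3$,
\[
\E_u\Big[\exp\Big(b\int_0^1\|u_s\|_{H^r}ds\Big)\sup_{s\le1}V_{\beta,\eta}(u_s)^{e^{cs}}\Big]
\le CV_{\beta,\eta}(u).
\]
Fix $V=V_{1,\eta}$ with $\eta$ small. Jensen's inequality and the Markov property then give, for
$b\ge0$ and $t>0$,
\begin{equation}\label{eq:V}
\E_u\big[e^{b\Lambda_t}V(u_t)\big]\le CV(u)^{\vartheta},\qquad
\E_u\sup_{s\le t}V(u_s)^4\le CV(u)^4 .
\end{equation}
Here $\vartheta=\vartheta(t)<1$, and $C$ is bounded for bounded $t$ and $b$. They also give
$\mu(V^2)<\infty$, and $\E_uV(u_n)\le C_VV(u)$ for all integers $n$ with one constant $C_V\ge1$.

\medskip\noindent\textbf{(K2)} \cite{BBPS1}. The process $Z_t$ is strong Feller, and
$t^{-1}\log\|A_{0,t}\|$ converges almost surely to a constant $\lambda>0$.

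\medskip\noindent\textbf{(K3)} \cite[Section 2]{BBPS3}. There are $c_0>0$ and functions
$\mathcal V_\kappa$, bounded in $L^1(\mu\otimes dy\,dy')$ uniformly for small $\kappa$, such that
\[
|\E_{\xi}g(\Xi_t)-\bar g|\le Ce^{-c_0t}\,\mathcal V_\kappa(\xi)\|g\|_\infty
\]
for bounded continuous $g$. Here $\bar g$ is the average of $g$ for $\mu\otimes dy\,dy'$.

\medskip\noindent\textbf{(K4)} \cite[Section 1]{BBPS3}. For small $\kappa$, the norm of
$\calE_{0,t}$ on mean zero $L^2$ functions satisfies
$\E\|\calE_{0,t}\|^2\le C\kappa^{-2}e^{-ct}$.

\section{Main theoretical results}\label{sec:main}
\subsection{Gaussian core and exponential tails}
\begin{thm}\label{thm:tails}
For every source $\chi$ there are $c,C>0$ such that, for all small $\kappa$ and
$0\le a\le\kappa^{-1/13}$,
\[
c\exp\Big(-\frac{Ca^2}{L+a}\Big)\le\PP(\Theta>a)\le C\exp\Big(-\frac{ca^2}{L+a}\Big).
\]
The upper bound holds for all $a\ge0$, and so does the bound $\PP(\Theta>a)\le e^{-c\kappa a^2}$.
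\end{thm}
The decay is therefore Gaussian up to $a\sim L$ and exponential beyond. The last bound shows
that some restriction on $a$ is necessary: on a bounded domain, exponential tails cannot extend
past $a\sim\kappa^{-1}$. The exponent $1/13$ has not been optimized.

\subsection{The Balkovsky--Fouxon law}
The exact rate involves the negative moments of the stretching factor.
\begin{prop}\label{prop:gamma}
For every $q\in\mathbb R$, the limit $\gamma(q)=-\lim_{n\to\infty}n^{-1}\log\E e^{-qS_n}$
exists, and the following hold.

\noindent 1) The function $\gamma$ is analytic and strictly concave, with
$\gamma(q)=\gamma(2-q)$, $\gamma(0)=0$ and $\gamma'(0)=\lambda$.

\noindent 2) For all $n$ and $z=(u,x,v)$, we have
$\E_z[e^{-qS_n}V(u_n)]\le C_qe^{-n\gamma(q)}V(u)$.

\noindent 3) Let $\calB=\{z:\|u\|_{\bfH}\le1\}$. For all large $n$ and all $z\in\calB$, we have
$\E_z[e^{-qS_n};Z_n\in\calB]\ge c_qe^{-n\gamma(q)}$.
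\end{prop}
For $q$ near zero, the underlying spectral theory is in \cite{BBPS2}. We need it on a
neighborhood of $[0,2]$. By part 1), $\gamma$ increases on $[0,1]$ to its maximum
$\gamma(1)>0$. Define
\begin{equation}\label{eq:J}
J(y)=\max_{0\le p\le1}\big\{y\sqrt{2\gamma(p)}-p\big\},\qquad y\ge0 .
\end{equation}

\begin{thm}\label{thm:BF}
There is $y_0>0$, and for each $\eps>0$ there is $\ell_0(\eps)>0$, both independent of the
source, with the following properties. Fix $\eps$ and $\chi$, and let $\kappa$ be small enough.

\noindent 1) For $0\le a\le\kappa^{-1/13}$,
\[
\log\PP(\Theta>a)\ge-LJ(a/L)-\eps(L+a).
\]
2) For $0\le a\le y_0L$,
\[
\log\PP(\Theta>a)\le-LJ(a/L)+\eps(L+a).
\]
3) If $\ell(\chi)<\ell_0(\eps)$, the bound in 2) holds for all $a\ge0$.

\noindent For $a\ge1$, the same statements hold with $f_\kappa(a)$ in place of $\PP(\Theta>a)$.
\end{thm}
In particular, for every source,
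\[
\lim_{\kappa\to0}L^{-1}\log f_\kappa(yL)=-J(y),\qquad 0<y\le y_0 .
\]
The formula holds for every $y>0$ if one lets $\kappa\to0$ and then $\ell(\chi)\to0$. This
ordering, $\sqrt\kappa\ll\ell\ll1$, is the regime for which the predictions of \cite{CFKL,BF}
were made. From \eqref{eq:J},
\[
J(y)\sim\tfrac12\lambda y^2\quad(y\to0),\qquad
J(y)=\sqrt{2\gamma(1)}\,y-1+o(1)\quad(y\to\infty).
\]
So the core corresponds to the variance $L/\lambda$, and in this regime the tails have slope
$\sqrt{2\gamma(1)}$. As an illustration, the isotropic white-in-time model has
$\gamma(p)=\lambda p(2-p)/2$, for which \eqref{eq:J} gives $J(y)=\sqrt{1+\lambda y^2}-1$.

\subsection{Lower and upper bounds of the conditional variance}
Define
\[
I(h)=\max_{0\le p\le1}\{\gamma(p)-ph\},\qquad
F(T)=TI(L/T)=\max_{0\le p\le1}\{T\gamma(p)-pL\}.
\]
For $0\le h\le\lambda$, the number $I(h)$ is the cost per unit time of stretching at rate $h$.
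Hence $F(T)$ is the cost for a cloud of size $\sqrt\kappa$ to stay small during a time $T$. The
next two results say that it is also the cost of the event $R\ge T$.

\begin{prop}\label{prop:lower}
For every $\chi$ and $\delta\in(0,1)$ there is $T_0$ such that
\[
\PP\big(R\ge(1-\delta)T\big)\ge e^{-F(T)-\delta T}\qquad\text{for }T_0\le T\le\kappa^{-1/12}.
\]
\end{prop}

\begin{prop}\label{prop:upper}
Let $0<p<1$ and $0<\omega<\gamma(p)$.

\noindent 1) If $\omega<c_0/2$, then $\PP(R>T)\le Ce^{pL-\omega T}$ for every $\chi$, all small
$\kappa$ and all $T\ge0$.

\noindent 2) For each $\delta>0$ there is $\ell_1>0$ such that, if $\ell(\chi)<\ell_1$, then
$\PP(R>T)\le Ce^{pL-\omega T+\delta(L+T)}$ for all small $\kappa$ and all $T\ge0$.
\end{prop}
We will see that $LJ(a/L)$ is the value of $a^2/(2T)+F(T)$ at its minimizer. This is the saddle
point value of the integral proposed in \cite[Section IV]{BF}.

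\subsection{Scalars with a mean gradient}
The setting of \cite{PSS,SS} has no random source. The scalar is $x^1+\theta^g$, where
superscripts $1$ denote first components, and the periodic part solves
\[
\partial_t\theta^g+u\cdot\nabla\theta^g=\kappa\Delta\theta^g-u^1 .
\]
The stationary solution is $\theta^g_t=-\int_{-\infty}^t\calE_{s,t}u^1_s\,ds$. Put
$\Theta^g=\theta^g_0(x)$. This variable is not conditionally Gaussian, but the events that make
$R$ large can also be made to carry the cloud a long way.

\begin{thm}\label{thm:grad}
There are $c,C>0$ such that, for all small $\kappa$ and $CL\le a\le\kappa^{-1/13}$,
\[
e^{-Ca}\le\PP(\pm\Theta^g>a)\le e^{-ca}.
\]
\end{thm}

\section{Proofs}\label{sec:proofs}
\subsection{Lower bound of the conditional variance}
Consider the event
\[
G(h,T,M)=\big\{\|u_t\|_{\bfH}\le M\text{ and }|S_t-ht|\le M\text{ for all }0\le t\le T\big\}.
\]
We first bound its probability, and then show that it keeps the diffusing particles together.

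\begin{lem}\label{lem:steer}
For each $\delta>0$ there are $M,c>0$ such that $\PP_z(G(h,T,M))\ge ce^{-T(I(h)+\delta)}$ for all
$z\in\calB$, $h\in[0,\lambda]$ and $T\ge1$.
\end{lem}
\begin{proof}
Let $|q|\le2$ and $\eta>0$. By Proposition~\ref{prop:gamma}, part 2), for $z\in\calB$ and
$\xi>0$,
\[
\E_z\big[e^{-qS_n};\ \pm(S_n-n\gamma'(q))>\eta n\big]
\le C\exp\big(-n[\gamma(q\mp\xi)\pm\xi\gamma'(q)+\xi\eta]\big).
\]
For small $\xi$ this is $o(e^{-n\gamma(q)})$. Subtract these two terms from the bound in part 3).
On what remains, $e^{-qS_n}\le e^{-qn\gamma'(q)+2\eta n}$. By \eqref{eq:V}, we can also discard
the paths with large $\sup_{t\le n}\|u_t\|_{\bfH}$. So for each large $n$ there is $M'$ with
\begin{equation}\label{eq:block}
\PP_z\Big(Z_n\in\calB,\ |S_n-n\gamma'(q)|\le\eta n,\ \sup_{t\le n}\|u_t\|_{\bfH}\le M'\Big)
\ge e^{-n(\gamma(q)-q\gamma'(q)+3\eta)},\quad z\in\calB .
\end{equation}

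Fix $h_0\in[0,\lambda]$. Then $h_0=\gamma'(p)$ for some $p\in[0,1]$, and
$I(h_0)=\gamma(p)-p\gamma'(p)$. By strict concavity and continuity, we can choose $q_-<p<q_+$
and $\eta$ so that, for all $h$ in a neighborhood of $h_0$,
\[
\gamma'(q_+)+\eta<h<\gamma'(q_-)-\eta,\qquad
\gamma(q_\pm)-q_\pm\gamma'(q_\pm)+3\eta\le I(h)+\delta .
\]
Take $n,M'$ for which \eqref{eq:block} holds at both $q_\pm$. On each interval $[jn,(j+1)n]$,
require the event in \eqref{eq:block} with $q=q_+$ if $S_{jn}>hjn$, and with $q=q_-$ otherwise.
The increment of $S_t-ht$ over a block then points towards zero, and its variation within the
block is at most $n(CM'+\lambda)$. Hence $|S_t-ht|\le2n(CM'+\lambda)$ throughout. The Markov
property over $\lceil T/n\rceil$ blocks gives the claim for $h$ near $h_0$. Finitely many such
neighborhoods cover $[0,\lambda]$.
\end{proof}

\begin{lem}\label{lem:cloud}
Suppose that $G(h,T,M)$ occurs, with $h\ge0$, $T\ge T_0(M)$ and $T^6\sqrt\kappa\,e^{hT}\le1$. Let
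$dX_t=-u_{T-t}(X_t)dt+\sqrt{2\kappa}\,dB_t$ and $X_0=x_T$. Then, with probability at least
$1-2/T$ with respect to $B$,
\[
|X_t-x_{T-t}|\le T^{-2}\qquad\text{for all }0\le t\le T .
\]
\end{lem}
\begin{proof}
Constants in this proof depend on $M$. In the moving frame $(v_t,v_t^\perp)$, the equation for
$A_{s,t}$ has an upper triangular coefficient matrix. Its diagonal is $(\dot S_t,-\dot S_t)$, and
its off-diagonal entry satisfies $|d_t|\le2\|\nabla u_t\|_\infty$. In this frame $A_{s,t}$
therefore has the entries $e^{\pm(S_t-S_s)}$ and
$\int_s^te^{S_t-S_r}d_r\,e^{-(S_r-S_s)}dr$. Consequently
\[
\|A_{s,t}^{-1}\|=\|A_{s,t}\|\le CTe^{h(t-s)},\qquad0\le s\le t\le T .
\]

By Doob's inequality, $\sup_{t\le T}|B_t|\le T$ with probability at least $1-2/T$. Work on this
event, and lift $\xi_t=X_t-x_{T-t}$ to $\mathbb R^2$. The function $\xi_t-\sqrt{2\kappa}B_t$
solves the linearized backward equation with a forcing of size at most
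$C(\sqrt\kappa\,T+|\xi_t|^2)$. The propagator of that equation from $s$ to $t$ is
$A_{T-t,T-s}^{-1}$. By Duhamel's formula, $w_t=\sup_{s\le t}e^{-hs}|\xi_s|$ satisfies
\[
w_t\le C_1T^3\sqrt\kappa+C_1T^2e^{hT}w_t^2,\qquad w_0=0 .
\]
For large $T$ we have $4C_1^2T^5\sqrt\kappa\,e^{hT}<1$, so the continuous function $w_t$ never
reaches $2C_1T^3\sqrt\kappa$. Thus $|\xi_t|\le2C_1T^{-3}\le T^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Given the whole velocity path, $x_T$ is uniform. By stationarity, we may therefore compute $R$ at
time $T$ and at the point $x_T$. Put
\[
h=\min\{\lambda,\ (L-6\log T)/T\}.
\]
Since $T\le\kappa^{-1/12}$, we have $h\ge0$. Moreover $T^6\sqrt\kappa\,e^{hT}\le1$ and
$TI(h)\le F(T)+6\log T$. By Lemma~\ref{lem:control}, $\PP(Z_0\in\calB)>0$. So
Lemma~\ref{lem:steer}, applied with $\delta/2$, gives
\[
\PP(G(h,T,M))\ge cT^{-6}e^{-F(T)-\delta T/2}.
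\]
On this event, Lemma~\ref{lem:cloud} and \eqref{eq:rho} yield $\rho(t)\ge1-C/T$ for $t\le T$.
As $\rho\ge0$, we get $R\ge T-C$. It remains to take $T_0$ large.
\end{proof}

\subsection{Upper bound of the conditional variance}
Fix $0<p<1$ and $0<\omega<\gamma(p)$. Put
\[
q=2-p,\qquad U(u,y,y')=|y-y'|^{-q}V(u).
\]
Then $\gamma(q)=\gamma(p)$, and $U$ is integrable for $\mu\otimes dy\,dy'$ because $q<2$.
Lyapunov functions of this form, with a small exponent, appear in \cite{BS,BBPS2,BBPS3}. The use
of a common molecular noise follows \cite{BBPS3}. The exponent $2-p$ is what produces the sharp
factor $e^{pL}$ in Lemma~\ref{lem:kernel}.

\begin{lem}\label{lem:drift}
For each large integer $\tau$ there is $D$ such that, for all small $\kappa$ and all
$\xi=(u,y,y')$,
\[
e^{\omega\tau}\,\E_\xi U(\Xi_\tau)\le U(\xi)+DV(u).
\]
\end{lem}
\begin{proof}
By Proposition~\ref{prop:gamma}, for large $\tau$ we have
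$e^{\omega\tau}\E_z[e^{-qS_\tau}V(u_\tau)]\le V(u)/2$ for all $z$. We claim that there is
$r_*>0$ such that, for $r_0\le r_*$ and small $\kappa$,
\begin{equation}\label{eq:near}
e^{\omega\tau}\,\E_\xi\big[(r_0/r_\tau)^qV(u_\tau)\big]\le V(u).
\end{equation}
Since $r_0/r_\tau\le e^{\Lambda_\tau}$, the left side is always at most $CV(u)^\vartheta$ by
\eqref{eq:V}. This proves \eqref{eq:near} for $u$ outside a bounded set.

For $u$ in that bounded set, write $y'=y+r_0v$ and $z=(u,y,v)$. On the event that
$\|u_t\|_{\bfH}+|B_t|\le M$ for $t\le\tau$, Gronwall's inequality gives
\[
|(Y_\tau'-Y_\tau)/r_0-A_{0,\tau}v|\le C_{M,\tau}(r_0+\sqrt\kappa).
\]
Hence $(r_0/r_\tau)^q-e^{-qS_\tau}\to0$ in probability as $r_0,\kappa\to0$, uniformly in $z$.
Both terms are at most $e^{q\Lambda_\tau}$, and $e^{q\Lambda_\tau}V(u_\tau)$ is bounded in $L^2$
by \eqref{eq:V}. This proves \eqref{eq:near}.

For $r_0>r_*$, use $e^{\omega\tau}\E_\xi U(\Xi_\tau)\le Cr_*^{-q}V(u)$.
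\end{proof}

\begin{lem}\label{lem:kernel}
Let $k(x,y)$ be the kernel of $\calE_{0,1}$, and put $g(u,y,y')=\E_u\int k(x,y)k(x,y')\,dx$. Then
$g\le Ce^{pL}U$.
\end{lem}
\begin{proof}
The function $k(\cdot,y)\le C/\kappa$ is the density of $\varphi_{0,1}(y)$, and
\[
|\varphi_{0,1}(y)-\Phi_{0,1}(y)|\le\sqrt{2\kappa}\,e^{\Lambda_1}\sup_{t\le1}|B_t|.
\]
Every $x$ is at distance at least $\frac12e^{-\Lambda_1}|y-y'|$ from one of $\Phi_{0,1}(y)$ and
$\Phi_{0,1}(y')$. In each of the two cases, integrate the corresponding factor using Markov's
inequality and bound the other by $C/\kappa$. This gives
\[
\int k(x,y)k(x,y')\,dx\le\frac C\kappa\Big(\frac{\sqrt\kappa\,e^{2\Lambda_1}}{|y-y'|}\Big)^q .
\]
Now apply \eqref{eq:V} and note that $\kappa^{q/2-1}=e^{pL}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $n\ge0$ be real. By stationarity, compute $\rho$ at time $n+1$, and let $k$ be the kernel of
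$\calE_{n,n+1}$. For $0\le s\le n$,
\[
\calE_{s,n+1}b_j(x)=\EB\int k(x,y)\,b_j(\varphi_{s,n}^{-1}y)\,dy
=\EB\int k(x,Y_n)\,b_j(Y_s)\,dy,
\]
because $\varphi_{0,n}$ preserves area. Square, apply Jensen's inequality to $\EB$, and sum over
$j$:
\begin{equation}\label{eq:jensen}
\rho(n+1-s)\le\EB\iint k(x,Y_n)k(x,Y_n')\,\chi(Y_s-Y_s')\,dy\,dy' .
\end{equation}

\noindent Part 1): Let $m_0=\chi(y-y')\,\mu(du)\,dy\,dy'$, and let $m_t$ be the image of this
signed measure under the transition kernel of $\Xi_t$. Take $s=0$ in \eqref{eq:jensen} and
average over $x$ and $u$. The Markov property at time $n$ and Lemma~\ref{lem:kernel} give
\[
\E\rho(n+1)\le C|m_n|(g)\le Ce^{pL}|m_n|(U).
\]
Since $m_0$ has total mass zero, (K3) gives $|m_t|(1)\le Ce^{-c_0t}$. Also
$|m_t|(V^2)\le C\mu(V^2)$, so $|m_t|(V)\le Ce^{-c_0t/2}$ by Cauchy--Schwarz. By
Lemma~\ref{lem:drift},
\[
|m_{t+\tau}|(U)\le e^{-\omega\tau}|m_t|(U)+Ce^{-c_0t/2}.
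\]
For $t\le\tau$, $|m_t|(U)$ is bounded by \eqref{eq:V}. Since $\omega<c_0/2$, iteration gives
$|m_t|(U)\le Ce^{-\omega t}$. Hence, by Markov's inequality,
\begin{equation}\label{eq:late}
\PP\Big(\int_N^\infty\rho(t)\,dt>1\Big)\le Ce^{pL-\omega N},\qquad N\ge1 .
\end{equation}
As $\rho\le1$, the choice $N=T-1$ proves the claim for $T\ge2$. For $T<2$ it is trivial.

\medskip\noindent Part 2): Apply \eqref{eq:late} with one fixed admissible pair in place of
$(p,\omega)$. This provides $K$, depending only on the flow, such that
\begin{equation}\label{eq:late2}
\PP\Big(\int_N^\infty\rho(t)\,dt>1\Big)\le Ce^{-\gamma(1)T}\qquad\text{for }N\ge K(L+T).
\end{equation}
Choose $\tau$ in Lemma~\ref{lem:drift} so large that $K\log(3C_V)\le\delta\tau$. Put
$\mathcal U=U+DV$ and
\[
H_t=\exp\Big(\omega\int_0^t|\chi(Y_s-Y_s')|\,ds\Big)\le e^{\omega t}.
\]
We claim that, if $\ell(\chi)<\ell_1$ and $\ell_1$ is small,
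\begin{equation}\label{eq:FK}
\E_\xi[H_\tau\,\mathcal U(\Xi_\tau)]\le3C_V\,\mathcal U(\xi).
\end{equation}
The point is that the constant does not depend on $\tau$.

Lemma~\ref{lem:drift} gives $\E_\xi[H_\tau U(\Xi_\tau)]\le\mathcal U(\xi)$. To treat the term
$DV$, define $\bar r$ by $\bar r^{-q}=De^{\omega\tau}C_V$. If $r_0\le\bar r$, then
$D\,\E_\xi[H_\tau V(u_\tau)]\le U(\xi)$. If $r_0>\bar r$, then $r_s\ge\bar re^{-\Lambda_\tau}$
for $s\le\tau$. Distinguishing whether $\bar re^{-\Lambda_\tau}\ge\ell_1$ or not, we find
\[
H_\tau\le e^{\omega\tau\ell_1}+e^{\omega\tau}\ell_1\bar r^{-1}e^{\Lambda_\tau}.
\]
By \eqref{eq:V}, $\E_\xi[H_\tau V(u_\tau)]\le2C_VV(u)$ once $\ell_1$ is small. This proves
\eqref{eq:FK}.

Let $n=j\tau$ be the first multiple of $\tau$ that is at least $K(L+T)$. For given $u$ and $x$,
the right side of \eqref{eq:jensen} is an average of $\chi(Y_s-Y_s')$ with respect to a
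probability measure that does not depend on $s$. Integrate in $s$ and use Jensen's inequality
for that measure. Lemma~\ref{lem:kernel} and \eqref{eq:FK} then give
\[
\E\exp\Big(\omega\int_0^{n+1}\rho\,dt\Big)\le C\iint\E[H_n\,g(\Xi_n)]\,dy\,dy'
\le Ce^{pL}(3C_V)^j\le Ce^{pL+\delta(L+T)} .
\]
If $R>T$, then $\int_0^{n+1}\rho\,dt>T-1$ or $\int_{n+1}^\infty\rho\,dt>1$. Markov's inequality
and \eqref{eq:late2} finish the proof, since $\omega<\gamma(1)$.
\end{proof}

\subsection{From the conditional variance to the PDF}
Let $\Psi(t)$ be the probability that a standard Gaussian exceeds $t\ge0$. Then
\[
\PP(\Theta>a)=\E\Psi(a/\sqrt R),\qquad ce^{-(t+1)^2/2}\le\Psi(t)\le e^{-t^2/2}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
We have $\PP(\Theta>a)\le e^{-a^2/(2T)}+\PP(R>T)$. Proposition~\ref{prop:upper}, part 1), with
$T=(L+a)/\omega$ gives the upper bound.

For $L\le a\le\kappa^{-1/13}$, apply Proposition~\ref{prop:lower} with $T=a$ and $\delta=1/2$.
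Since $F(T)\le\gamma(1)T$, we get $\PP(\Theta>a)\ge e^{-Ca}$.

For $a\le L$, take $T=c_1L$. With probability at least $1/2$ we have
$\Lambda_T\le2T\,\E\Lambda_1$, which is at most $L/2$ if $c_1$ is small. For the path $X$ of
Lemma~\ref{lem:cloud}, Gronwall's inequality then gives
$|X_t-x_{T-t}|\le\sqrt2\,\kappa^{1/4}\sup_{s\le T}|B_s|$. By \eqref{eq:rho}, $R\ge T/2$ on this
event for small $\kappa$. Thus $\PP(\Theta>a)\ge ce^{-Ca^2/L}$.

Finally, let $t\ge1/\kappa$. Nash's bound on the time interval $[-1/\kappa,0]$ and the
Poincar\'e inequality give $\|\calE_{-t,0}b_j\|_\infty\le Ce^{-\kappa t}\|b_j\|_{L^2}$. Hence
$R\le C/\kappa$ for every velocity path, which gives the last bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BF}]
The case $a=0$ is trivial. For $a>0$, the maximum defining $J(a/L)$ is attained at the unique
$p_*\in(0,1)$ with
\[
\sqrt{2\gamma(p_*)}\big/\gamma'(p_*)=a/L,
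\]
and $p_*$ increases with $a/L$.

\medskip\noindent Part 1): Put $T=a/\sqrt{2\gamma(p_*)}=L/\gamma'(p_*)$. Then $T\ge L/\lambda$.
Treating $p_*\le1/2$ and $p_*>1/2$ separately shows that $T\le C(L+a)$. So
Proposition~\ref{prop:lower} applies for small $\kappa$. The maximum defining $F(T)$ is also
attained at $p_*$, which gives
\[
\frac{a^2}{2T}+F(T)=a\sqrt{2\gamma(p_*)}-p_*L=LJ(a/L).
\]
Since $a^2/T\le Ca$, we obtain for $\delta\le1/2$
\[
\log\PP(\Theta>a)\ge\log\Psi\Big(\frac a{\sqrt{(1-\delta)T}}\Big)-F(T)-\delta T
\ge-LJ(a/L)-C\delta(L+a)-C(1+\sqrt a).
\]
Here $C$ does not depend on $\delta$. Take $\delta$ small, and then $\kappa$ small.

\medskip\noindent Parts 2) and 3): Suppose that $\PP(R>T)\le Ce^{p'L-\omega'T}$ for all
$T\ge0$, and let $0<\omega''<\omega'$. The inequality
$a^2/(2R)+\omega''R\ge a\sqrt{2\omega''}$ gives
\[
\PP(\Theta>a)\le e^{-a\sqrt{2\omega''}}\,\E e^{\omega''R}\le Ce^{p'L-a\sqrt{2\omega''}} .
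\]
Fix $p_0\in(0,1)$ with $\gamma(p_0)\le c_0/2$. By Proposition~\ref{prop:upper}, for each fixed
$p\in(0,1)$, small $\kappa$ and all $a\ge0$,
\[
\log\PP(\Theta>a)\le pL-a\sqrt{2\gamma(p)}+\tfrac12\eps(L+a),
\]
provided that either $p\le p_0$, or $\ell(\chi)$ is small in terms of $p$ and $\eps$. Choose a
finite grid in $(0,1)$ that contains $p_0$, so fine that $p$ and $\sqrt{2\gamma(p)}$ vary by at
most $\eps/2$ on each of the intervals into which it divides $[0,1]$. Using a grid point adjacent
to $p_*$ proves part 3). It also proves part 2) with $y_0=\sqrt{2\gamma(p_0)}/\gamma'(p_0)$,
because $a\le y_0L$ implies $p_*\le p_0$.

\medskip\noindent The density: Since $f_\kappa$ is nonincreasing on $(0,\infty)$, for $1\le a<b$,
\[
b^{-1}\big(\PP(\Theta>a)-\PP(\Theta>b)\big)\le f_\kappa(a)\le\PP(\Theta>a-1).
\]
The upper bounds transfer to $f_\kappa$ because $J$ is Lipschitz. For the lower bound, take $b$
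to be a large multiple of $L+a$. Then $\PP(\Theta>b)\le\frac12\PP(\Theta>a)$ by
Theorem~\ref{thm:tails}, and $\log b=o(L+a)$.
\end{proof}

\subsection{Mean gradient}
\begin{proof}[Proof of Theorem~\ref{thm:grad}]
Split the integral defining $\theta^g_0$ at time $-n$, for an integer $n\ge1$. By the maximum
principle, the recent part is bounded by a copy of $\Lambda_n$. Iterating \eqref{eq:V} gives
$\E e^{\Lambda_n}\le C^n$. By Nash's bound on $[-1,0]$, (K4) and Cauchy--Schwarz, the supremum
norm of the remote part has expectation at most $C\kappa^{-3/2}e^{-cn}$. Thus
\[
\PP(\|\theta^g_0\|_\infty>a)\le C^ne^{1-a}+C\kappa^{-3/2}e^{-cn}.
\]
Taking $n$ to be a small multiple of $a$ gives
\begin{equation}\label{eq:sup}
\PP(\|\theta^g_0\|_\infty>a)\le e^{-ca}\qquad\text{for }a\ge C_2L .
\end{equation}
This contains the upper bound.

For the lower bound, let $D_t=\int_0^tu_s^1(x_s)\,ds$. We claim that there are $M',c>0$ such that,
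for either sign and every $z\in\calB$,
\begin{equation}\label{eq:block2}
\PP_z\Big(Z_2\in\calB,\ \pm S_2\ge0,\ D_2\le-1,\ \sup_{t\le2}\|u_t\|_{\bfH}\le M'\Big)\ge c .
\end{equation}
By Lemma~\ref{lem:control}, with probability at least $1/2$ the state $Z_1$ lies in a fixed
compact set and $|S_1|+|D_1|\le C_3$. By the same lemma, the function
\[
z\mapsto\PP_z(\|u_1\|_{\bfH}<1,\ \pm S_1>C_3,\ D_1<-C_3-1)
\]
is positive and lower semicontinuous. It is therefore bounded below on that compact set. The
Markov property and \eqref{eq:V} give \eqref{eq:block2}.

By \eqref{eq:sup}, the event $\{Z_0\in\calB,\ \|\theta_0^g\|_\infty\le C_2L\}$ has probability
bounded below for small $\kappa$. It depends only on the velocity up to time $0$. Let $T$ be an
even integer in $[4a,4a+2]$. Concatenate $T/2$ events of the form \eqref{eq:block2}, choosing
each sign to push $S_t$ towards zero as in Lemma~\ref{lem:steer}. With probability at least
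$e^{-CT}$, we then have $\|\theta^g_0\|_\infty\le C_2L$, $D_T\le-T/2$, and $G(0,T,M)$ for a
fixed $M$. On this event Lemma~\ref{lem:cloud} gives
\[
\theta^g_T(x_T)=-\EB\int_0^Tu^1_{T-t}(X_t)\,dt+\calE_{0,T}\theta^g_0(x_T)\ge\frac T2-C-C_2L .
\]
The right side exceeds $a$ when $a\ge2C_2L$ and $\kappa$ is small. The left side has the law of
$\Theta^g$. For $-\Theta^g$, require $D_2\ge1$ in \eqref{eq:block2} instead.
\end{proof}

\section{Discussion and Conclusions}\label{sec:disc}
This article establishes exponential tails for a passive scalar in a Navier--Stokes flow, both
with a random source and with a mean gradient. For a source, the conditional Gaussian structure
places all the non-Gaussianity in one random variable, the Gramian $R$. Its large values come
from long periods of weak stretching. Their cost gives the Balkovsky--Fouxon law, without any
linearization of the velocity field or assumption on its time correlations.

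Several questions are not answered here. The lower bounds do not cover the levels between
$\kappa^{-1/13}$ and the cutoff $\kappa^{-1}$. For a source at the scale of the torus, we do not
know whether the rate $J$ remains exact beyond $y_0L$, since large scale barriers to mixing might
be cheaper than weak stretching. With a mean gradient, the slope of the tails is only bounded
above and below. Finally, the proof of Proposition~\ref{prop:gamma} uses the strong Feller
property, so it does not apply when only finitely many velocity modes are forced.

\section*{Appendix}
\appendix
Section~\ref{app:control} records the standard support and tightness properties used above.
Section~\ref{app:spec} proves Proposition~\ref{prop:gamma}.

\section{Controllability of the Lagrangian process}\label{app:control}
\begin{lem}\label{lem:control}
Let $t>0$ and $D_t=\int_0^tu^1_s(x_s)ds$. The law of $(Z_t,S_t,D_t)$ under $\PP_z$ is weakly
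continuous in $z$, and tight for $z$ in bounded sets. The laws of $Z_t$ and of $(u_t,S_t,D_t)$
have full support.
\end{lem}
\begin{proof}
Write \eqref{eq:NS} in mild form,
\begin{equation}\label{eq:mild}
u_s=e^{\nu s\Delta}u_0-\int_0^se^{\nu(s-r)\Delta}\Pi(u_r\cdot\nabla u_r)\,dr+\zeta_s,
\end{equation}
where $\Pi$ is the Leray projection and $\zeta$ is the stochastic convolution. By the classical
two-dimensional theory \cite{KS}, the path $u\in C([0,t];\bfH)$ is a continuous function of
$(u_0,\zeta)$ that is bounded on bounded sets. By parabolic smoothing, $u_t-\zeta_t$ is then
bounded in $H^{\sigma+1/2}$. Moreover $(x_t,v_t,S_t,D_t)$ is a continuous function of the path and
of $(x_0,v_0)$, with $|S_t|+|D_t|\le\Lambda_t$. This gives continuity and tightness.

Every mode is forced, so $\zeta$ has full support among continuous paths starting at $0$. Any
continuous path starting at $u_0$ solves \eqref{eq:mild} for some such $\zeta$, and thus lies in
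the support of $u$. Choose a path that first goes very quickly from $u_0$ to $0$, and at the end
goes very quickly from $0$ to the desired velocity. In between, use smooth stream functions that
are quadratic polynomials near the particle. They prescribe its velocity and its trace free
velocity gradient at will. So they can translate the particle, rotate $v$ and stretch $v$ by any
given amounts.
\end{proof}

\section{Moment Lyapunov exponents}\label{app:spec}
The compactness argument below is of a known type for Feynman--Kac semigroups; see
\cite{Wu,FRS}.

\begin{proof}[Proof of Proposition~\ref{prop:gamma}]
Let $\mathcal C_V$ be the space of continuous functions of $z$ with
$\|f\|=\sup|f|/V<\infty$. Put $\calT^tf(z)=\E_z[e^{-qS_t}f(Z_t)]$ and $\calT=\calT^1$, and let
$P_t$ be the case $q=0$. By \eqref{eq:V}, for Borel $f$,
\begin{equation}\label{eq:small}
|\calT^tf|\le C\|f\|V^\vartheta,
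\end{equation}
and the operator $\calT$ is an entire function of $q$. In Steps 1 to 3, $q$ is real.

\medskip\noindent\emph{Step 1: $\calT^tf$ is continuous for Borel $f$ with $\|f\|<\infty$.}
Write $\calT^tf=\calT^sg_s$ with $g_s=\calT^{t-s}f$. The norms $\|g_s\|$ are bounded. By (K2) and
a truncation, $P_sg_s$ is continuous. Furthermore,
\[
|\calT^sg_s-P_sg_s|(z)\le C\,\E_z\big[\Lambda_se^{|q|\Lambda_s}V(u_s)\big],
\]
and by \eqref{eq:V} this tends to zero uniformly on bounded sets as $s\to0$.

\medskip\noindent\emph{Step 2: $\calT$ is compact on $\mathcal C_V$.}
Let $t=1/3$ and $\mathfrak m=\sum_j2^{-j}P_t(z_j,\cdot)$, where $(z_j)$ is dense. By the strong
Feller property, every $P_t(z,\cdot)$ is absolutely continuous with respect to $\mathfrak m$.
Given $\|f_n\|\le1$, pass to a subsequence such that $f_n/V\to f/V$ weak-$*$ in
$L^\infty(\mathfrak m)$, with $\|f\|\le1$. Then
$g_n=\sup_{k\ge n}|\calT^t(f_k-f)|$ decreases pointwise to zero. The continuous functions
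$\calT^tg_n$ also decrease to zero, uniformly on compact sets by Dini's theorem. By tightness and
\eqref{eq:V}, $\calT^{2t}g_n\to0$ uniformly on bounded sets. By \eqref{eq:small}, this convergence
holds in $\mathcal C_V$. Hence $\calT f_n\to\calT f$.

\medskip\noindent\emph{Step 3: the leading eigenvalue.}
By Jensen's inequality, $\E e^{-qS_n}\ge e^{-n|q|\E\Lambda_1}$, so the spectral radius $r$ of
$\calT$ is positive. The Krein--Rutman theorem gives a nonzero eigenfunction $\psi\ge0$ and a
nonzero positive eigenfunctional $\pi$ for $r$.

Let $g\in\mathcal C_V$ be nonnegative and nonzero. By Lemma~\ref{lem:control}, the continuous
function $\calT^{1/2}g$ is positive everywhere. By tightness, $\calT g$ is then bounded below by
a positive constant on each bounded set. In particular, so is $\psi$. With \eqref{eq:small} we
also get $\calT V\le\frac r2V+C\calT g$. Applying $\pi$ shows that $\pi(g)>0$. Normalize so that
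$\pi(\psi)=1$.

Suppose that $\calT f=re^{i\phi}f$ with $f\ne0$. The function $\calT|f|-r|f|$ is nonnegative and
annihilated by $\pi$, so it vanishes. Thus $|\calT f|=\calT|f|$. Since the kernel has full
support, $f$ is a constant multiple of $|f|$. It follows that $e^{i\phi}=1$ and $\pi(f)\ne0$. So
the eigenspace of $r$ is one-dimensional, and $\pi(\psi)\ne0$ excludes a Jordan block. Therefore
\[
r^{-n}\calT^nf\to\pi(f)\psi\quad\text{in }\mathcal C_V .
\]
Taking $f=1$ shows that $\gamma(q)$ exists and equals $-\log r$. Taking $f=V$ gives part 2).
Taking a nonzero continuous $f$ with $0\le f\le\mathbf 1_{\calB}$ gives part 3).

\medskip\noindent\emph{Step 4: part 1).}
A simple dominant eigenvalue depends analytically on $q$, and H\"older's inequality shows that
$\gamma$ is concave. For $A\in SL_2(\mathbb R)$, the circle map $v\mapsto Av/|Av|$ has Jacobian
$|Av|^{-2}$, and $A^{-1}$ has the same singular values as $A$. This gives the classical identity
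\[
\int|Av|^{q-2}\,dv=\int|A^{-1}w|^{-q}\,dw=\int|Av|^{-q}\,dv,
\]
and so $\gamma(2-q)=\gamma(q)$. Clearly $\gamma(0)=0$. The exponential Chebyshev inequality gives
$S_n/n\to\gamma'(0)$ in probability. Since $v_0$ is uniform and independent of $A_{0,n}$, the
differences $S_n-\log\|A_{0,n}\|$ are tight. Hence $\gamma'(0)=\lambda>0$ by (K2). By symmetry
$\gamma'(1)=0$, so $\gamma$ is not affine. Being analytic and concave, it is strictly concave.
\end{proof}

\end{document}
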